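\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb C}{\mathbb P}}
\def\tX{\widetilde X}
\def\tC{\widetilde C}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}

\begin{document}

\title{Counting circle actions on symplectic six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how many Hamiltonian circle actions on closed symplectic six-manifolds
can have the same fixed point data. If the fixed points are isolated and their
weights satisfy a nonresonance condition, which holds for almost all weights,
we show that there is at most one, up to equivariant symplectomorphism.
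It follows that every Hamiltonian circle action with isolated fixed points on
$\CP^3$ is conjugate to a linear action. More generally, we complete the
classification of such actions when the second Betti number is one.
The proof uses pseudoholomorphic curves in resolutions of the reduced spaces.

\smallskip

Nous montrons qu'une action hamiltonienne du cercle sur une vari\'et\'e
symplectique ferm\'ee de dimension six, \`a points fixes isol\'es et non
r\'esonants, est d\'etermin\'ee par ses donn\'ees aux points fixes.
En particulier, toute action hamiltonienne du cercle \`a points fixes isol\'es
sur $\CP^3$ est conjugu\'ee \`a une action lin\'eaire.
\end{abstract}

\maketitle

\section{Introduction}

A \textbf{Hamiltonian circle action} on a symplectic manifold $(M,\omega)$ is an
action of $S^1=\R/2\pi\Z$ whose generating vector field $\xi$ satisfies
$\iota(\xi)\omega=-dH$ for a function $H$, the \textbf{momentum map}.
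In this paper, a \textbf{space} is a triple $(M,\omega,H)$ in which
\emph{$M$ is closed, connected and six-dimensional},
\emph{the action is faithful}, and \emph{the fixed points are isolated}.
An \textbf{isomorphism} is an equivariant symplectomorphism that respects $H$.
Each fixed point $p$ has an equivariant Darboux chart in which
$H=H(p)+\frac12\sum w_j|z_j|^2$. The nonzero integers $w_1,w_2,w_3$ are the
\textbf{weights} at $p$, and the \textbf{index} of $p$ is twice the number of
negative weights.

In dimension four, Hamiltonian torus actions are classified by Delzant's
polygons \cite{De} and Karshon's graphs \cite{Ka}. Building on Delzant's
theorem, Karshon, Kessler and Pinsonnault \cite{KKP} count the toric actions on
any given four-manifold. The known classifications in higher dimensions mostly
concern actions whose reduced spaces are points or surfaces \cite{De,KT}.
For a circle acting on a six-manifold the reduced spaces are symplectic
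four-orbifolds, and much less is known. Gonz\'alez \cite{Go}, in work revisited
by Kessler and Wardenski \cite{KW}, treats semi-free actions under a rigidity
assumption on the reduced spaces. Tolman \cite{To} lists the possible weights
when $b_2(M)=1$. Her list consists of two infinite families and two sporadic
cases, and McDuff \cite{M09} proves existence and uniqueness in the sporadic
cases. We know of no earlier uniqueness theorem that allows arbitrarily large
weights, even on $\CP^3$.

\bigskip

The \textbf{fixed point data} of a space consist of the finite set $M^{S^1}$
together with
\begin{enumerate}
\item the value of $H$ and the weights at each point;
\item for each $k\ge2$, the partition of $M^{S^1}$ by the connected components
of $M^{\Z_k}$;
\item the image of the restriction map $H^2_{S^1}(M;\Q)\to\Q^{M^{S^1}}$.
\end{enumerate}

A fixed point of index four, with weights $(-a,-b,k)$, is \textbf{resonant} if
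$$ k=ia+jb\quad\text{for some positive integers $i$ and $j$.} $$
A fixed point of index two is \textbf{resonant} if it is resonant for the
reversed action.

\bigskip

Our main result is a six-dimensional analogue of the uniqueness part of
Karshon's classification.

\begin{Theorem}\label{main}
Let $M$ and $M'$ be spaces, and let $f\colon M^{S^1}\to (M')^{S^1}$ be a
bijection that preserves the fixed point data. Suppose that $M$ has no resonant
point of index four, or that it has no resonant point of index two.
Then $f$ extends to an isomorphism $M\to M'$.
\end{Theorem}

There is no assumption on the Betti numbers or on the symplectic class, and the
weights need not be pairwise coprime. Resonance is rare. It cannot occur if
$k<a+b$ or if $\gcd(a,b)>1$. Since there are $O(R\log R)$ pairs $(i,a)$ with
$ia\le R$, only $O(R^2\log^2R)$ of the $R^3$ triples $1\le a,b,k\le R$ are
resonant.

Here are two consequences.

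\begin{Corollary}\label{minimal}
Up to rescaling $\omega$ and adding a constant to $H$, every space with $b_2=1$
is isomorphic to $\CP^3$ with a linear action, to the quadric threefold with
the action of a circle in $SO(5)$, or to one of the Fano threefolds $V_5$ and
$V_{22}$ with the action described in \cite{M09}.

In particular, the conjugacy classes of faithful Hamiltonian circle actions
with isolated fixed points on $\CP^3$ are enumerated by the integers $0<a<b<c$
with $\gcd(a,b,c)=1$, the action having weights $(0,a,b,c)$ on $\C^4$.
\end{Corollary}

\begin{Corollary}\label{toric}
Let $M$ be a closed symplectic toric six-manifold. For a set of density one of
primitive vectors in $\Z^3$, the corresponding subcircle has the following
property. Every space with the same fixed point data is symplectomorphic to
$M$, and its circle action extends to a toric action.
\end{Corollary}

Theorem \ref{main} is the case of an empty level in the next result, which
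allows resonant points of both indices. Let $f$ preserve the fixed point data.
It matches each component $N$ of $M^{\Z_k}$ with a component $f(N)$ of
$(M')^{\Z_k}$, and each $y\in H^2_{S^1}(M;\Q)$ with a class $f(y)$.
An equivariant map $\varphi$ between regular levels is \textbf{compatible}
with $f$ if it sends points of $N$ to points of $f(N)$ and satisfies
$\varphi^*f(y)=y$, for all $N$ and $y$.

\begin{Theorem}\label{level}
Let $f$ preserve the fixed point data, and let $t$ be a regular value. Suppose
that there is no resonant point of index four above $t$ and no resonant point
of index two below $t$. Then every equivariant diffeomorphism
$H^{-1}(t)\to (H')^{-1}(t)$ that is compatible with $f$ and preserves the
reduced symplectic forms extends to an isomorphism $M\to M'$ that induces $f$.
\end{Theorem}

For example, if $[\omega]$ is a positive multiple of $c_1(M)$, we can normalize
so that $H(p)=-(w_1+w_2+w_3)$ at every fixed point. If $0$ is a regular value,
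then the hypothesis holds at $t=0$. So the uniqueness question for these
spaces, which appear in a conjecture of Fine and Panov \cite{FP}, reduces to a
question about one four-orbifold.

We do not know whether Theorem \ref{main} holds for all resonant spaces.
At a resonant point, the sphere that collapses in the reduced space has
self-intersection at most $-2$ in the resolution. Our proof shows that the
symplectic isotopy classes of these spheres are the only possible further
invariants. We do not treat fixed surfaces, nor the question of which fixed
point data occur.

Like \cite{Go,M09}, we build the isomorphism by moving through the levels of
$H$. The use of resolutions of the reduced spaces comes from \cite{M09}, and
the comparison of symplectic forms by inflation comes from
\cite{M98,M01,MO}. As in \cite{KKP}, we follow an exceptional sphere as the
almost complex structure varies. The new point is that we need no information
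about the symplectomorphism groups of the intermediate reduced spaces.
The two spaces together give a single \emph{path} of almost complex structures.
For a generic path, each of its members is tamed in the cohomology class of
every one of the reduced forms, including the singular form at the critical
level. Contracting the path along itself then gives the required isotopy.

\section{Holomorphic curves in the reduced spaces}

Fix a regular level $P$ of a space. The \textbf{reduced space} $X=P/S^1$ is an
orbifold with charts $\C^2/\Z_m$, where $\Z_m$ acts diagonally. We regard forms
on $X$ as basic forms on $P$, and isotopies are equivariant isotopies of $P$.
A \textbf{stratum} is a connected component of the set of orbits with a given
stabilizer. The singular set $\Sigma\subset X$ consists of isolated points and
of closed surfaces, the \textbf{orbifold curves}, which cross transversally.
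Along an orbifold curve, the generic stabilizer splits $TX$ into a tangent part
and a normal part. These are orthogonal for every symplectic form.

Let $\C^*=\R_+\times S^1$ act faithfully and diagonally on $\C^3$.
A \textbf{point model} is $((\C\setminus0)\times\C^2)/\R_+$, for weights
$(-k,a,b)$ with $k\ge1$. Its \textbf{core} is the orbit $z_2=z_3=0$.
A \textbf{sphere model} is $((\C^2\setminus0)\times\C)/\R_+$, for weights
$(-a,-b,k)$ with $a,b\ge1$ and $k\neq0$. Its core is the three-sphere $z_3=0$.
The quotient of a model by $S^1$ is a complex orbifold; we use the word ``core''
also in the quotient. An \textbf{embedding} is a germ, along the cores, of an
equivariant open embedding into $P$ of a finite disjoint union of models.
It is \textbf{tame} for a symplectic form $\tau$ on $X$ if $\tau$ tames the
complex structures of the models along the cores.

The tame embeddings of a point model with a given core form a connected space.
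Indeed, the invariant tame complex structures on a slice form a contractible
space, and the centralizer of a cyclic group in $GL(2,\C)$ is connected.

\begin{Lemma}\label{position}
Let $\tau_\rho$ be a path of symplectic forms on $X$, and let $e_\rho$ be a path
of tame embeddings. After pulling back by an isotopy, $e_\rho$ is independent
of $\rho$, and the following holds. Let $\Lambda$ be the union of $\Sigma$ and
the cores. Then the complex structures of the models extend to a complex
structure $J_\Lambda$ near $\Lambda$ that is tamed along $\Lambda$ by every
$\tau_\rho$.
\end{Lemma}

\begin{proof}
Add a path of tame embeddings of a point model at each isolated singular point
that is not in a core, and apply the equivariant isotopy extension theorem.
Choose linear charts at the remaining points of the orbifold curves where the
stabilizer jumps. Over the rest of each orbifold curve, choose a complex
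structure, a holomorphic structure on the normal bundle, and a tubular
neighbourhood, extending those already given and with the symplectic
orientations. This defines $J_\Lambda$. It is tamed along the orbifold curves
because their tangent and normal parts are orthogonal.
\end{proof}

An almost complex structure $J$ on $X$ is \textbf{adapted} if it equals
$J_\Lambda$ near $\Lambda$. The underlying space of $X$ is then a complex
surface near $\Lambda$, with cyclic quotient singularities. Take its minimal
resolution. Then blow up the crossing points of the curves that lie over
$\Lambda$, and the cores of the point models with $k=1$. We obtain a smooth
almost complex manifold $(\tX,J)$. Let $\Gamma=\bigcup\Gamma_i$ be the union of
the curves in $\tX$ that lie over $\Lambda$. They are embedded and cross
transversally.

Below, $Y$ denotes either $X$, or the orbifold obtained from $X$ by collapsing
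the cores of the sphere models with $k>0$. Such a core becomes the origin of
the chart $\C^2/\Z_k$ given by $z_3=1$. Let $\pi\colon\tX\to Y$ be the natural
map, and identify $H^2(Y;\R)$ with its image under $\pi^*$. The curves that
$\pi$ contracts have a negative definite intersection matrix. We identify
homology with cohomology by Poincar\'e duality. A class is \textbf{$J$-tame} if
it contains a closed form that tames $J$. The $J$-tame classes form an open
convex cone.

\begin{Lemma}\label{currents}
If $X$ has a $J$-tame class, then so does $\tX$. If $\alpha\in H^2(Y;\R)$, and
$\alpha-E$ is $J$-tame on $\tX$ for some real combination $E$ of contracted
curves, then $\alpha$ is $J$-tame on $Y$.
\end{Lemma}

\begin{proof}
We use Sullivan's criterion \cite{Su}, which is an application of the
Hahn--Banach theorem and holds equally on orbifolds. A class is $J$-tame if and
only if it is positive on every nonzero closed $J$-positive current of
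dimension two. Such a class exists if and only if none of these currents is
exact.

Near $\Lambda$, a closed positive current $T$ on $Y$ is locally $dd^c$ of an
invariant plurisubharmonic function on an orbifold chart. These functions
descend to the underlying complex space and pull back to $\tX$. This defines a
closed positive current $\pi^*T$ in the class $\pi^*[T]$, which is nonzero if
$T$ is. Since $\alpha\cdot T=(\alpha-E)\cdot\pi^*T$, the second claim follows.

Now let $Y=X$, and let $S$ be an exact positive current on $\tX$. Pulling back
local potentials to the orbifold charts gives a closed positive current on the
complement of finitely many points of $X$. It extends across these points
\cite{Ha} to a closed positive current $T$. The difference $S-\pi^*T$ is closed,
has order zero, and is supported on the contracted curves, so it is a real
combination $E$ of them. Hence $[T]=0$, and so $T=0$. Then $[E]=0$, and
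definiteness gives $E=0$. Thus $S=0$.
\end{proof}

\begin{Lemma}
With any taming form, $\tX$ is a rational symplectic manifold.
\end{Lemma}

\begin{proof}
Up to blowups, the diffeomorphism type of $\tX$ depends only on $X$. Near the
minimum of $H$, the reduced space is a weighted projective plane. Passing a
critical level changes it by weighted blowups and blowdowns \cite{GS,Gd}, which
in the Darboux charts are birational maps of toric surfaces. So some blowup of
$\tX$ is diffeomorphic to a rational surface. The claim follows from
\cite{LL95,M90}.
\end{proof}

For $B\in H_2(\tX;\Z)$, let $d(B)=\frac12(B^2+c_1(B))$ and
$p(B)=1+\frac12(B^2-c_1(B))$. The \textbf{forward cone} is the component of
$\{\alpha^2>0\}$ that contains the taming classes. A class is
\textbf{exceptional} if it is represented by an embedded symplectic sphere of
self-intersection $-1$; distinct exceptional classes intersect nonnegatively.
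We use two known facts, which hold for every tamed $J$ on $\tX$.

\begin{enumerate}
\item[(G)] Suppose that $B$ is exceptional, or that $B$ is in the forward cone
and $d(B)\ge0$. Then through any $d(B)$ points there passes a $J$-holomorphic
cycle in the class $B$, that is, a positive integer combination of irreducible
curves. This follows from Taubes's theorem and the wall crossing formula; see
\cite{Ta,LL01,MO}.
\item[(I)] If $\alpha$ is $J$-tame and $B$ is an embedded $J$-holomorphic curve,
then $\alpha+sB$ is $J$-tame for all $s\ge0$ with $(\alpha+sB)\cdot B>0$.
This is the inflation lemma of McDuff and Bu\c{s}e, as proved in
\cite[Lemma 1.1]{CPP}.
\end{enumerate}

Let $J_\rho$ be a path of adapted structures, each tamed by some form on $X$.
Fix a closed regular neighbourhood $U\subset\tX$ of the preimage of $\Lambda$,
so small that every $J_\rho$ equals $J_\Lambda$ near $U$. The path is
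\textbf{generic} if, for all $B$ and $g$, the simple $J_\rho$-curves of genus
$g$ and class $B$ that are not contained in $U$ form, as $\rho$ varies, a
manifold of dimension
$$ 2(c_1(B)+g-1)+1=2\bigl(d(B)-p(B)+g\bigr)+1. $$
A small perturbation outside $U$ makes any path generic \cite{MS}. We can keep
the ends fixed if we only ask for genericity on the open interval.

\begin{Lemma}\label{decompose}
Let $J$ belong to a generic path. The class of every irreducible $J$-curve in
$\tX$ is a nonnegative combination of classes of the $\Gamma_i$ and of other
embedded $J$-curves, each of which is an exceptional sphere or has nonnegative
self-intersection.
\end{Lemma}

\begin{proof}
Consider a curve of class $B$ and genus $g$ that is not in $\Gamma$. If it lies
in $U$, then $B=\sum n_i\Gamma_i$, where $n_i$ is its intersection number with
a $J_\Lambda$-holomorphic disc normal to $\Gamma_i$. So $n_i\ge0$.

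Otherwise, genericity and the adjunction formula give $d(B)\ge p(B)-g\ge0$.
Note that $B^2=d(B)+p(B)-1$. If the curve is embedded and $B^2<0$, then
$d(B)=g=0$, and it is an exceptional sphere.

If the curve is not embedded, then $g<p(B)$, so $d=d(B)\ge1$ and $B^2\ge1$.
The nonembedded simple curves in the class $B$ that leave $U$ form a countable
union of manifolds of dimension at most $2d-1$. So we can choose $d$ points
outside $U$ that do not all lie on one of them. By (G), some cycle in the class
$B$ passes through these points. Either it is one embedded curve, or all its
components have smaller area than $B$. The areas of $J$-curves are bounded
below by a positive constant, so we conclude by induction on the area.
\end{proof}

\begin{Theorem}\label{cone}
Let $J_\rho$ be a generic path, and let $\alpha\in H^2(Y;\R)$. Suppose that
$\alpha^2>0$ and that, for one value $\rho_0$, the class $\alpha$ is positive on
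every $J_{\rho_0}$-curve that $\pi$ does not contract. Then $\alpha$ is
$J_\rho$-tame on $Y$ for every $\rho$.
\end{Theorem}

\begin{proof}
Taming is an open condition, so the taming forms on $\tX$ along the path are
deformation equivalent. They therefore have the same forward cone and the same
exceptional classes. By (G), every rational class in the forward cone has a
multiple that is represented by a $J_\rho$-cycle. Taking $\rho=\rho_0$, we see
that $\alpha$ lies in the forward cone.

Fix $\rho$. Write a neighbourhood of $\alpha$ inside the convex cone spanned by
finitely many rational classes in the forward cone, and apply Lemma
\ref{decompose}. We obtain embedded $J_\rho$-curves $B_1,\ldots,B_n$, of the
types listed there, whose convex cone contains a neighbourhood of $\alpha$.

We claim that $\alpha\cdot B_j>0$ unless $B_j$ is contracted. If
$B_j\subset\Gamma$, this holds because $B_j$ is $J_{\rho_0}$-holomorphic.
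If $B_j^2\ge0$, it holds because $B_j$ lies in the closed forward cone.
Otherwise $B_j$ is exceptional and not in $\Gamma$. By (G) its class is
represented by a $J_{\rho_0}$-cycle. If $\alpha\cdot B_j\le0$, this cycle
consists of contracted curves. These meet $B_j$ nonnegatively, which
contradicts $B_j^2=-1$.

Choose a small combination $E$ of contracted curves that has negative
intersection with each of them. Then $(\alpha-E)\cdot B_j>0$ for all $j$.
Let $\alpha_0$ be a small $J_\rho$-tame class on $\tX$. Then
$\alpha-E=\alpha_0+\sum r_jB_j$ with $r_j\ge0$. The classes
$$ \alpha_s=\alpha_0+s\sum r_jB_j,\qquad 0\le s\le1, $$
are positive on every $B_j$, because this holds for $s=0$ and $s=1$.
By (I) there is an $\epsilon>0$, independent of $s$, such that if $\alpha_s$ is
$J_\rho$-tame then so is each $\alpha_s+n\epsilon r_jB_j$. The average of these
classes is $\alpha_{s+\epsilon}$. Hence $\alpha_1=\alpha-E$ is $J_\rho$-tame,
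and Lemma \ref{currents} applies.
\end{proof}

The next theorem is the only place where nonresonance is used.

\begin{Theorem}\label{isotopy}
Let $\tau_\rho$, for $-1\le\rho\le1$, be a path of symplectic forms on $X$.
Let $e_+$ and $e_-$ be embeddings of the same union of models, tame for $\tau_1$
and $\tau_{-1}$ respectively. Suppose that
\begin{enumerate}
\item[(a)] $e_+$ and $e_-$ send each orbit of each core into the same stratum;
\item[(b)] for each sphere model, the two images of the core are rationally
homologous in $X$, and $k$ is not of the form $ia+jb$ with $i,j\ge1$.
\end{enumerate}
Then $e_-$ and $e_+$ are joined by a path $e_\rho$ of embeddings that are tame
for $\tau_\rho$.
\end{Theorem}

\begin{proof}
For the sphere models it is enough to join the cores by a smooth family of
disjoint invariant three-spheres with $\tau_\rho$-symplectic quotients.
Indeed, a tame embedding with a given core is determined, up to a contractible
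choice, by an orientation preserving equivariant diffeomorphism of the
three-sphere and an equivariant framing of its normal bundle. Both choices form
connected spaces. This is because the quotient is a two-sphere with at most two
cone points, of different orders, and $H^1(S^2)=0$.

If $\gcd(a,b)>1$, then the core is the closure of a stratum. By (a), we can take
the constant family.

Suppose that $\gcd(a,b)=1$. The core $C$ then consists of free orbits, except
for the orbits $z_2=0$ and $z_1=0$, which have stabilizers $\Z_a$ and $\Z_b$.
If $a>1$, use the coordinates $x=z_2$ and $y=z_3$ near the first orbit.
The group $\Z_a$ acts faithfully on $x$, and it acts on $y$ by the $q$th power
of this character, where $0\le q<a$ and $k+qb\equiv0\pmod a$. The functions
$(x^a,\,y/x^q)$ are coordinates on an open subset of the minimal resolution.
There, $x^a=0$ is an end curve of the exceptional chain if $q>0$ and an orbifold
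curve if $q=0$. The proper transform $\tC$ is given by $y/x^q=0$.
Put $q=0$ if $a=1$, and define $q'$ in the same way at the second orbit.
Since $C^2=-k/ab$, in the minimal resolution
$$ -\tC^2=\frac{k+qb+q'a}{ab}=:n . $$
If $n\ge2$, then $k=\bigl((n-1)b-q'\bigr)a+(a-q)b$, contrary to (b).
So $\tC^2\ge-1$.

In each of these sphere models, mark the nonfree orbits of the core and
$\tC^2+1$ of its free orbits. Neighbourhoods of the marked orbits are point
models. By (a), the restrictions of $e_\pm$ to them are joined by a path of tame
embeddings. Apply Lemma \ref{position} to this path. Then $e_+=e_-$ near the
marked orbits, and the images $C_\pm$ of the core are $J_\Lambda$-holomorphic
near $\Lambda$. Their proper transforms $\tC_\pm\subset\tX$ are embedded spheres
of self-intersection $-1$. They meet $\Gamma$ in the same way, so by (b) they
lie in the same class $A$. The number $A\cdot\Gamma_i$ is $0$ or $1$, and the
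components of $\Gamma$ that meet $A$ are pairwise disjoint.

Choose a path $J_\rho$ of adapted structures, tamed by $\tau_\rho$ and generic
on the open interval, such that all the curves $C_\pm$ are
$J_{\pm1}$-holomorphic. Let $-1<\rho<1$. By (G) and Lemma \ref{decompose}, $A$
is a nonnegative combination of embedded $J_\rho$-curves. Since $A^2=-1$, one of
them has negative intersection with $A$. It is not in $\Gamma$, and it does not
have nonnegative self-intersection. So it is exceptional, and hence its class
is $A$. Thus, for every $\rho$, there is a unique embedded $J_\rho$-sphere
$\tC_\rho$ in the class $A$. These spheres are automatically regular \cite{MS},
so they form a smooth family.

By positivity of intersections, spheres that come from different models are
disjoint, and $\tC_\rho$ meets the same components of $\Gamma$ as $\tC_\pm$,
each once and transversally. At such a crossing its image in $X$ has the form
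$y=x^qg_\rho(x^a)$ with $g_\rho$ holomorphic. (For $q=0$ we recentre the chart
along the orbifold curve. For $q=1$ we may need a linear change of coordinates,
and a marked free orbit is treated in the same way, with $a=q=1$.) This is a
smooth curve in the orbifold chart. So the preimages in $P$ form the required
family of three-spheres.

It remains to treat the point models of the original embedding. If the stratum
is a point, the spheres just constructed avoid it, by their intersection
numbers with $\Gamma$. Otherwise the stratum is connected, and the spheres meet
it in codimension at least two. So the cores can be joined by disjoint paths
that avoid the spheres. These paths lift to paths of tame embeddings with the
given ends.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{level}}

We first describe the reduced form at a critical level. Let $p$ have index two
or four. In a Darboux chart, the quotient of $\{H=H(p)\}\setminus\{p\}$ is
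$(\C^2\setminus0)/\Z_k$, where $\pm k$ is the weight whose sign differs from the
other two. Its reduced form is $\sigma=dd^c\psi$, where $\psi$ is a constant
multiple of the function $|z|^2$ on the level set. The function $\psi$ is
continuous and vanishes only at the origin. Away from the origin it is smooth,
and $dd^c\log\psi\ge0$, since this form is induced from the Fubini--Study form.

\begin{Lemma}\label{pin}
Let $\tau$ be a closed form near the origin of $\C^2/\Z_k$ that tames the
complex structure. By adding the differential of a one-form supported in a
small ball, and smooth away from the origin, we can change $\tau$ into a taming
form that equals $\sigma$ on a punctured neighbourhood of the origin.
\end{Lemma}

\begin{proof}
Let $w$ be the coordinate on $\C^2$, and let $\tau_0=dd^c\psi_0$ be the
$(1,1)$-part of $\tau$ at the origin, with $\psi_0$ a positive Hermitian form.
Write $\tau-\tau_0=d\gamma$, with $\gamma$ invariant and $O(|w|)$.
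The $(1,1)$-part of $d\gamma$ is $O(|w|)$. Choose a radial cutoff $\chi$ with
small support, equal to $1$ near the origin, with $|d\chi|\le\epsilon/|w|$.
For small $\epsilon$, the form $\tau-d(\chi\gamma)$ is taming, and it equals
$\tau_0$ near the origin.

Next, replace $\psi_0$ in a smaller ball by a regularized maximum of $\psi_0$
and $\delta\psi+\delta$, with $\delta>0$ small. The form now equals
$\delta\sigma$ near the origin. Finally, replace $\delta\psi$ there by
$g(\psi)$. Here $xg'(x)$ is positive with positive derivative, equals $x$ for
very small $x$, and equals $\delta x$ beyond a small value of $x$. The form
$dd^cg(\psi)$ is a combination, with positive coefficients, of the semipositive
forms $dd^c\log\psi$ and $d\log\psi\wedge d^c\log\psi$. So is $\sigma$.
Hence $dd^cg(\psi)$ is positive.
\end{proof}

Let $f$, $t$ and $\varphi$ be as in Theorem \ref{level}. For $t_0\ge t$, a
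\textbf{partial isomorphism up to $t_0$} is an isomorphism $\Phi$ between
neighbourhoods of $H^{-1}[t,t_0]$ and $(H')^{-1}[t,t_0]$ that extends $\varphi$
and agrees with $f$ on the fixed points.

\begin{Proposition}\label{cross}
Let $\Phi$ be a partial isomorphism up to a regular value $t_0>\min H$.
Let $t_0<c<\max H$, and suppose that $[t_0,c)$ contains no critical value.
Then there is a partial isomorphism up to $c$.
\end{Proposition}

\begin{proof}
\emph{Step 1: a diffeomorphism.}
Choose Darboux charts at the fixed points $p$ on the level $c$, if there are
any, and at the points $f(p)$. On the complement of the fixed points, choose an
invariant vector field $v$ with $dH(v)=1$ that is proportional, in these charts,
to the gradient of $H$. Choose $v'$ on $M'$ in the same way, with $v'=\Phi_*v$
near the level $t_0$. Their flows identify all levels in $[t_0,c)$ of both
spaces with $P=H^{-1}(t_0)$. Let $X=P/S^1$ and $\ell=c-t_0$. Let $\tau_\rho$ be
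the reduced form of $M$ at the level $t_0+\rho$ if $0\le\rho<\ell$, and the
reduced form of $M'$ at the level $t_0-\rho$ if $-\ell<\rho\le0$.

The charts of $M$ give an embedding $e_+$, with a point model for each fixed
point of index two and a sphere model for each fixed point of index four.
Its cores are the intersections of $P$ with the descending discs. It is tame for
$\tau_\rho$ when $\rho$ is close to $\ell$. Likewise, $M'$ gives an embedding
$e_-$ of the same models.

We check the hypotheses of Theorem \ref{isotopy}. An orbit with stabilizer
$\Z_m$ in the core of $p$ lies in the component $N$ of $M^{\Z_m}$ through $p$.
The levels of $H|_N$ are connected. So the orbits of $N\cap P$ with stabilizer
exactly $\Z_m$ form a single stratum, and $N\cap H^{-1}[t,t_0]$ is connected.
The latter set meets the level $t$ or contains a fixed point, so $\Phi$ sends it
into $f(N)$. This proves (a).

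Let $y\in H^2_{S^1}(M;\Q)$. The class $\Phi^*f(y)-y$ on $H^{-1}[t,t_0]$ vanishes
on the level $t$ and at the fixed points. So it vanishes, because the
equivariant Euler classes of the descending discs are not zero divisors
\cite{Ki}. Thus $y$ and $f(y)$ induce the same class on $X$, and by \cite{Ki}
every class in $H^2(X;\Q)$ arises in this way. If $p$ has index four, its core
bounds an equivariantly contractible disc. So the integral of $y$ over the core
is $y(p)$ times a number that depends only on the weights. The same holds for
$f(p)$. Since $p$ is not resonant, this proves (b).

Theorem \ref{isotopy} now gives a path $e_\rho$. Since taming is an open
condition, we may take it to be constant near $0$ and equal to $e_\pm$ near
$\pm\ell$. Apply Lemma \ref{position}, with an isotopy that is the identity near
$\rho=0$ and constant near $\pm\ell$. This amounts to changing $v$ and $v'$ on
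some levels strictly between $t_0$ and $c$. Afterwards, $e_\rho$ is constant.
Let $Z\subset X$ be the union of its cores.

The flows extend $\Phi$ to an equivariant diffeomorphism $\Psi$ on
$\{t\le H<c\}$ that preserves $H$. Near the upper parts of the descending discs,
$\Psi$ is the identity in the Darboux charts. So $\Psi$ extends to a
neighbourhood of the level $c$: by the charts near the fixed points, and by the
flows elsewhere. Let $\omega_1=\Psi^*\omega'$. Its momentum map is $H$, and it
equals $\omega$ up to a level slightly above $t_0$ and near the upper parts of
the descending discs.

Integrating $\iota(v)(\omega_1-\omega)$ along the flow, starting from the level
$t_0$, gives a basic one-form $\beta$ with $d\beta=\omega_1-\omega$. Near the
upper parts of the descending discs, $\beta$ is pulled back from a closed form
near $Z$. That form is exact, since the components of $Z$ are points and
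spheres. Subtract the differential of a cutoff of its primitive. Then $\beta$
extends smoothly past the level $c$, and it vanishes near the fixed points and
near $\{H\le t_0\}$.

\smallskip
\emph{Step 2: a path of almost complex structures.}
The flows identify the reduced spaces at the level $c$, with the fixed points
removed, with $X\setminus Z$. So $\tau_{\pm\ell}$ are defined on $X\setminus Z$.
Near $Z$, the forms $\tau_\rho$ with $|\rho|$ close or equal to $\ell$ are the
reduced forms of the Darboux charts, which are K\"ahler for $J_\Lambda$.
Choose a generic path $J_\rho$, for $|\rho|\le\ell$, of adapted structures
tamed by $\tau_\rho$. For $t_0\le s\le c$ and $0\le r\le1$, put
$$ J_{s,r}=J_{(1-2r)(s-t_0)} . $$
At the level $s$, the reduced form $\omega^s$ of $\omega$ tames $J_{s,0}$, and
the reduced form of $\omega_1$ tames $J_{s,1}$.

We claim that, for each $(s,r)$, there is a one-form $\gamma$ on the reduced
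space such that $\omega^s+d\gamma$ tames $J_{s,r}$, and such that $\gamma$
vanishes near $Z$ if $s=c$. For $s<c$, this is Theorem \ref{cone} with $Y=X$ and
$\alpha=[\omega^s]$.

For $s=c$, let $\alpha=\lim_{s\to c}[\omega^s]$. This class vanishes on the
spheres in $Z$, so it lies in $H^2(Y;\R)$, where $Y$ is obtained by collapsing
them. For $s$ close to $c$, the forms $\omega^s$ tame $J_\ell$, and they converge
on compact subsets of $X\setminus Z$ to the taming form $\omega^c$.
Hence $\alpha^2>0$, and $\alpha$ is positive on every $J_\ell$-curve that is not
contracted. By Theorem \ref{cone} and Lemma \ref{pin}, $J_{c,r}$ is tamed on
$X\setminus Z$ by a closed form that represents $\alpha$ and equals $\omega^c$
near $Z$. Its difference from $\omega^c$ has a primitive $\gamma$. The ends of
$X\setminus Z$ are rational homology spheres, so we can make $\gamma$ vanish
near $Z$. This proves the claim.

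\smallskip
\emph{Step 3: Moser's method.}
Extend each $\gamma$ by the flow to a basic one-form on nearby levels, vanishing
near the fixed points. The condition that $\omega^s+d\gamma$ tames $J_{s,r}$
persists for nearby $(s,r)$ with $s\le c$. This includes the case $s=c$, because
on a fixed neighbourhood of $Z$ we have $\gamma=0$ and $J_{s,r}=J_\Lambda$.
Near $r=0$ and near $s=t_0$ we can take $\gamma=0$, and near $r=1$ we can take
$\gamma=\beta$. Choose a finite partition of unity $\chi_i(s,r)$ subordinate to
the resulting cover, and let
$$ \beta_r=\sum_i\chi_i(H,r)\,\gamma_i,\qquad \omega_r=\omega+d\beta_r . $$
Then $\beta_0=0$ and $\beta_1=\beta$. Each $\beta_r$ is basic, so $\omega_r$ has
momentum map $H$. Since $dH$ vanishes on the levels, the reduced form of
$\omega_r$ at the level $s$ is $\sum_i\chi_i(s,r)(\omega^s+d\gamma_i)$. It tames
$J_{s,r}$, so it is nondegenerate. Therefore $\omega_r$ is nondegenerate at the
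nonfixed points of $H^{-1}[t,c]$. Near the fixed points it equals $\omega$.
By compactness, all the $\omega_r$ are symplectic near $H^{-1}[t,c]$.

Define $V_r$ by $\iota(V_r)\omega_r=-\partial_r\beta_r$. This vector field is
invariant. It is tangent to the levels, because $\beta_r$ is basic. It vanishes
near the fixed points and near $\{H\le t_0\}$. Composing its time one flow with
$\Psi$ gives a partial isomorphism up to $c$.
\end{proof}

It remains to pass the maximum. For pairwise coprime weights, compare
\cite{Ch}.

\begin{Lemma}\label{cap}
Let $P=S^5$ be a level near the maximum, in a Darboux chart. The group of
equivariant diffeomorphisms of $P$ that preserve the reduced form $\tau$ is
connected.
\end{Lemma}

\begin{proof}
Let $\phi$ belong to this group, and let the weights be $(-a,-b,-m)$.
Let $e_+$ be the standard embedding of the sphere model with $k=-m$ and core
$Z=\{z_3=0\}$, and let $e_-=\phi\circ e_+$. In $P$, each stabilizer occurs on
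only one stratum, and $H^2(P/S^1;\R)$ is spanned by $[\tau]$. So Theorem
\ref{isotopy} applies to the constant path $\tau$, and gives a path $e_\rho$.
The forms $e_\rho^*\tau$ are cohomologous and tame the same complex structure
along the core. By Moser's method, we may assume that they are all equal.
The vector field that generates $e_\rho$ is then the lift of a Hamiltonian
vector field near $Z/S^1$, and it can be cut off. So we may assume that $\phi$
is the identity near $Z$.

We have $P\setminus Z=S^1\times_{\Z_m}E$, where $E\subset\C^2$ is an open
ellipsoid. There, $\phi(\theta,x)=(\theta+h(x),F(x))$. Here $h$ is an invariant
real function, $F$ is a $\Z_m$-equivariant symplectomorphism, and both have
compact support. We deform $h$ linearly to zero. To deform $F$ to the identity
we repeat Gromov's argument \cite{Gr} equivariantly. By conjugating with
dilations, it is enough to find an isotopy with compact support in $\C^2$.

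View $F$ as a symplectomorphism of $S^2\times S^2$, with factors of the same
large area. Join the standard structure $J_0$ to $F^*J_0$ by invariant
compatible structures $J_r$ that are standard near the two spheres at infinity.
Each $J_r$ has two transverse foliations by holomorphic spheres, which are
invariant by uniqueness. Recording where the leaves meet the spheres at
infinity gives equivariant diffeomorphisms $F_r$, with $F_0=\mathrm{id}$ and
$F_1=F$, that are the identity near infinity. The pullback of the product form
by $F_r$ tames $J_r$. So Moser's method, with invariant compactly supported
primitives, changes $F_r$ into a symplectic isotopy with the same ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
By reversing the action, it is enough to extend $\varphi$ to $\{H\ge t\}$, using
a fixed extension near the level $t$. If this level is nonempty, such an
extension is given by the equivariant coisotropic embedding theorem. If
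$t<\min H$, we start instead from Darboux charts at the minima.

By repeated use of Proposition \ref{cross}, we obtain a partial isomorphism
$\Phi$ up to a level that lies in Darboux charts at the maxima of both spaces.
In these charts, identify the levels by dilation. Then $\Phi$ is a path, indexed
by the level, in the group of Lemma \ref{cap}. Continue this path smoothly until
it reaches the identity. This extends $\Phi$ to an equivariant diffeomorphism
$\Psi$ on $\{H\ge t\}$ that preserves $H$ and all the reduced forms, and that is
symplectic near the maximum. As in Step 1 above,
$\Psi^*\omega'-\omega=d\beta$, where $\beta$ is basic and is supported in the
region where we continued the path. The forms $\omega+r\,d\beta$ all have the
same reduced forms, so they are symplectic. Moser's method, as in Step 3,
completes the proof.
\end{proof}

Theorem \ref{main} follows by taking $t<\min H$ or $t>\max H$.

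\section{Proof of Corollaries \ref{minimal} and \ref{toric}}

\begin{proof}[Proof of Corollary \ref{minimal}]
By Tolman's classification \cite{To}, $M$ has four fixed points, and its
weights, its integral cohomology ring and its Chern classes are those of one of
the listed spaces, say $M'$. Normalize both spaces so that $[\omega]/2\pi$
generates $H^2(\,\cdot\,;\Z)$. Let $s(p)$ be the sum of the weights at $p$, and
let $c_1=\nu[\omega]/2\pi$. After adding constants, $H=-s/\nu$ at the fixed
points of both spaces. Up to a translation, these values are
$$ (0,a,b,c),\qquad(-b,-a,a,b),\qquad(-3,-2,2,3),\qquad(-6,-5,5,6) $$
in the four cases, where $\gcd(a,b,c)=1$ in the first case and $\gcd(a,b)=1$ in
the second. The image of $H^2_{S^1}$ is spanned by $H$ and the constants.
So parts (1) and (3) of the fixed point data agree.

For part (2), fix $k\ge2$. A component of $M^{\Z_k}$ of dimension two contains
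two fixed points, and one of dimension four contains at least three. So the
weights determine the partition, unless it consists of two pairs. Suppose that
$M$ and $M'$ give different pairings. Together, the four pairs form a cycle
through the four points. Hence the weights along all four spheres have the same
absolute value $m$, which is a multiple of $k$. The areas of these spheres lie
in $2\pi\Z$, so $m$ divides all the differences between the four values of $H$.
This is only possible for the quadric, with $m=k=2$ and with $a$ and $b$ odd.
But then the minimum has the two even weights $b\pm a$, so its component has
dimension four. This is a contradiction.

Finally, the point $p_1$ of index two lies below the point $p_2$ of index four,
so $s(p_1)>s(p_2)$. Thus $s(p_2)<0$ or $s(p_1)>0$. In the first case $p_2$ is
not resonant, and in the second case $p_1$ is not resonant. So Theorem
\ref{main} applies. The statement about $\CP^3$ follows, because the cohomology
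ring distinguishes the four cases and the weights distinguish the linear
actions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toric}]
At each of the finitely many fixed points of the torus, the weights of a
subcircle are the coordinates of its generator in a basis of $\Z^3$. Among the
generators of length at most $R$, only $O(R^2)$ have a zero weight at some fixed
point, and only $O(R^2\log^2R)$ have a resonant point. The number of primitive
generators of length at most $R$ has order $R^3$. For the remaining subcircles,
apply Theorem \ref{main} and transport the toric action.
\end{proof}

\end{document}
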